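\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmq}[thm]{Remark}

\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bB}{\mathbf B}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pb}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\F}{\mathscr F}
\newcommand{\R}{\mathscr R}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator*{\avg}{avg}

\title{Cartesian square roots of K-systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Thouvenot asked whether two measure-preserving systems with isomorphic Cartesian squares must be isomorphic. We show that the answer is negative, even for K-systems: for every $h\in\,]0,\infty]$, there are two K-systems of entropy $h$ whose Cartesian squares are isomorphic, although neither is a factor of the other. More generally, Cartesian products of K-systems realize equidecomposability for any action of a countable group on a countable algebra of sets. It follows that every countable commutative semigroup embeds in the semigroup of isomorphism classes of K-systems. Our systems come with explicit weak Pinsker filtrations, and we tell them apart using the extremality of Bernoulli processes.
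\end{abstract}

\tableofcontents

\section{Introduction}

In 1970, Ornstein proved that entropy classifies Bernoulli shifts \cite{O1,O2}. Since entropy adds under Cartesian products, his theorem also says how Bernoulli shifts multiply: they behave like positive numbers under addition. In particular, a Bernoulli shift is determined by its Cartesian square.

The following years showed how little of this picture survives among K-systems. Ornstein built a K-system that is not Bernoulli \cite{O3}, and then, with Shields, uncountably many \cite{OS}. Rudolph found non-isomorphic K-automorphisms $T$ and $S$ such that $T\circ T$ and $S\circ S$ are isomorphic \cite{Ru1}. His theory of minimal self-joinings \cite{Ru2} later gave a systematic source of counterexamples about roots, powers and weak isomorphism, and Hoffman developed a version of it for K-systems \cite{Ho}.

One question of this kind, due to Thouvenot, was not settled by those constructions:
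\[
\text{does }\ \bX\times\bX\cong\bY\times\bY\ \text{ imply }\ \bX\cong\bY\,?
\]
The partial answers are positive. Ryzhikov proved the implication for a generic transformation \cite{Ry1}. Ryzhikov and Troitskaya obtained it when the powers of the Koopman operator have suitable weak limits \cite{RT}, and Ku\l aga \cite{Ku} and Ryzhikov \cite{Ry2} proved results of the same nature for flows. In positive entropy, Thouvenot showed that a Bernoulli factor of finite entropy can be cancelled from a product of systems with the weak Pinsker property \cite{Th}. In 2018, Austin established that property for all ergodic systems \cite{Au}. We know of no earlier counterexample to Thouvenot's question.

Our starting point is Benzoni's work on weak Pinsker filtrations \cite{Be}. Splitting off Bernoulli factors repeatedly produces a filtration by factors whose entropy tends to zero, and Benzoni proposed to study a K-system through the far end of that filtration. His main theorem, based on ideas of Thouvenot, says that on a Bernoulli system such a filtration has a subsequence of product type. The mechanism is \emph{extremality}: conditioning a long Bernoulli name on a small amount of information barely moves its law in the $\bar d$ metric.

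We use the same mechanism in the opposite direction. Suppose that a slowly varying symbol can be read from a process even after a small proportion of the process has been altered. By extremality, that symbol cannot come from a Bernoulli factor, so it must come from the far end of the filtration. We build K-systems in which this far end is a prescribed network of symbols. Any finite part of the network contributes only a Bernoulli factor, while every factor map must match the remote parts of the networks node by node.

As a result, Cartesian products of K-systems can imitate the cutting and reassembling of sets under a group action. The group generated by two reflections of the circle then answers Thouvenot's question in a strong form: there are K-systems of any prescribed positive entropy with isomorphic Cartesian squares, neither of which is a factor of the other.

Several ingredients have precedents. The two reflections come from Laczkovich's graph without a measurable matching \cite{La}. Non-unique square roots of Boolean algebras were found by Hanf \cite{Ha}, and Ketonen \cite{Ke} proved the embedding theorem for Boolean algebras that we transfer to K-systems. Displaying each level of a hierarchy through well-separated patterns at the level below goes back to Ornstein \cite{O3}, Feldman \cite{Fe} and Vershik \cite{Ve}. Concentration of measure was used to distinguish non-Bernoulli K-systems by Austin \cite{Au2}.

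Section~\ref{s:prelim} collects the tools and states the answer to Thouvenot's question. Section~\ref{s:net} constructs the systems. Section~\ref{s:main} proves our main result, Theorem~\ref{t:main}. Section~\ref{s:ex} applies it to two examples.

\section{Cartesian products and related questions}\label{s:prelim}

\subsection{Basic notation}

A \emph{system} is an invertible measure-preserving transformation of a Lebesgue probability space. We write $h(\bX)$ for its entropy and $\bX\times\bY$ for the Cartesian product. A system is \emph{K} if its Pinsker factor is trivial. It is \emph{Bernoulli} if it is isomorphic to the shift on an i.i.d.\ process with values in a standard Borel space. We allow the one-point system, so that any finite or countable product of Bernoulli systems is Bernoulli.

Following \cite{Be}, a \emph{weak Pinsker filtration} is a decreasing sequence of factors $(\F_k)_{k\ge0}$, starting with the whole $\sigma$-algebra, such that each $\F_k$ is generated by $\F_{k+1}$ and an independent Bernoulli factor, and the entropy of $\F_k$ tends to $0$. (The indices are negative in \cite{Be}.)

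For a process $\xi$ and a finite interval $J\subset\Z$, we write $\xi_J$ for the corresponding name and $\avg_{t\in J}$ for the average over $J$. The law of a random variable is denoted by $\mathcal L(\cdot)$. The $\bar d$ distance between two laws on names indexed by $J$ is the minimum of $\avg_{t\in J}\Pb(\xi(t)\ne\tilde\xi(t))$ over their couplings.

\subsection{Reminders on Bernoulli systems}

We use the following classical results.

\begin{thm}\label{t:classic}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Bernoulli systems of equal entropy, finite or infinite, are isomorphic \cite{O1,O2}.
\item A stationary, irreducible and aperiodic Markov chain on a finite set is Bernoulli \cite{FO}.
\item An ergodic system of finite entropy has a Bernoulli factor of the same entropy \cite{Si}.
\item Bernoulli systems are K, and the Pinsker factor of a product is the product of the Pinsker factors \cite{Gl}.
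\end{enumerate}
\end{thm}

We need extremality only for Markov chains, but with an explicit bound. The next lemma is a weak form of Marton's inequality \cite{Ma}.

\begin{lem}[Extremality]\label{l:extremal}
Let $\Xi$ be a stationary Markov chain on a finite set. Assume that its transition matrix dominates $d>0$ times a stochastic matrix with identical rows. Let $\kappa$ be a random variable on the same space with at most $q$ values, and let $J=[0,L[$. Then
\[
\sum_k\Pb(\kappa=k)\;\bar d\bigl(\mathcal L(\Xi_J\mid\kappa=k),\mathcal L(\Xi_J)\bigr)\le\frac1d\sqrt{\frac qL}.
\]
\end{lem}

\begin{proof}
Let $f$ be a function of $\Xi_J$ that is $1$-Lipschitz for the normalized Hamming distance. Two copies of the chain started at different states can be coupled so that they merge with probability at least $d$ at each step and then stay together. Their expected number of disagreements is at most $1/d$. Hence each of the $L$ increments of the martingale $\E[f\mid\Xi(0),\dots,\Xi(t)]$ is bounded by $1/(dL)$, and $\operatorname{Var}f\le1/(d^2L)$.

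By Kantorovich duality, the $k$-th term of the sum equals $\E[\mathbf 1_{\kappa=k}(f_k-\E f_k)]$ for some such function $f_k$. It is therefore at most $\Pb(\kappa=k)^{1/2}/(d\sqrt L)$. Finally, $\sum_k\Pb(\kappa=k)^{1/2}\le\sqrt q$.
\end{proof}

\subsection{Equidecomposability}

Let a countable group $G$ act on a non-empty set $\Omega$, and let $\R$ be a countable $G$-invariant algebra of subsets of $\Omega$.

\begin{defi}
Two sets $U,V\in\R$ are \emph{equidecomposable}, written $U\sim V$, if there are a finite partition $U=\bigsqcup_iU_i$ with $U_i\in\R$ and elements $g_i\in G$ such that $V=\bigsqcup_ig_iU_i$. We write $U\precsim V$ if $U$ is equidecomposable with a subset of $V$.
\end{defi}

\subsection{The square root problem}

\begin{quest}[Thouvenot, see \cite{Ry2}]
If $\bX\times\bX$ and $\bY\times\bY$ are isomorphic, are $\bX$ and $\bY$ isomorphic?
\end{quest}

We will obtain the following answer in Section~\ref{s:reflections}.

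\begin{thm}\label{t:square}
For every $h\in\,]0,\infty]$, there are K-systems $\bX$ and $\bY$ of entropy $h$ such that $\bX\times\bX\cong\bY\times\bY$, and neither of $\bX$ and $\bY$ is a factor of the other.
\end{thm}

\section{Weak Pinsker filtrations generated by networks of counters}\label{s:net}

\subsection{Networks}

\begin{defi}
A \emph{scheme} assigns to each integer $\tau\ge1$, called a \emph{type}, a finite non-empty set $\Lambda(\tau)$ of types larger than $\tau$. A \emph{network} over this scheme is a countable set $\V$ of \emph{nodes}, together with a type $\tau(u)$ for each node $u$ and, for each $\sigma\in\Lambda(\tau(u))$, a node $u\sigma$ of type $\sigma$. The nodes $u\sigma$ are the \emph{controllers} of $u$.
\end{defi}

We fix a scheme, and all networks are taken over it. A \emph{path} from the type $\tau$ is a finite, possibly empty, sequence $\pi=(\sigma_1,\dots,\sigma_r)$ with $\sigma_1\in\Lambda(\tau)$ and $\sigma_{i+1}\in\Lambda(\sigma_i)$. It leads from a node $u$ of type $\tau$ to the node $u\pi:=u\sigma_1\cdots\sigma_r$. The set of all nodes $u\pi$ is $\cone(u)$, and $\cone(F):=\bigcup_{u\in F}\cone(u)$. Since types increase along a path,
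\begin{equation}\label{e:paths}
\text{at most $2^\sigma$ paths from a given type end at the type $\sigma$.}
\end{equation}
In particular, a cone contains at most $2^\sigma$ nodes of type $\sigma$.

A \emph{subnetwork} is a subset that contains the controllers of its nodes. A subnetwork $\W\subset\V$ is \emph{cofinal} if $\cone(u)\setminus\W$ is finite for every $u\in\V$. The intersection of two cofinal subnetworks is cofinal. A cofinal subnetwork of a cofinal subnetwork $\W$ is also cofinal in $\V$, because $\cone(u)\cap\W$ is a finite union of cones of nodes of $\W$.

\subsection{Counters and parameters}

Given integers $P\ge q$ and $p\in\,]0,1[$, a \emph{$(P,q,p)$-counter} is the following stationary Markov chain on $\Z/P\Z\times\Z/q\Z$. At each step, it is redrawn uniformly with probability $p$, and otherwise it moves from $(\theta,\omega)$ to $(\theta+1,\omega)$. It \emph{slips} at a step if its new state is not $(\theta+1,\omega)$. Its \emph{reading} is
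\[
\omega+\lfloor q\theta/P\rfloor\in\Z/q\Z,\qquad\text{where }0\le\theta<P.
\]
The reading is uniformly distributed, and it changes at a given step with probability at most $p+q/P$. A counter is Bernoulli by Theorem~\ref{t:classic}, and its entropy tends to $0$ with $p$.

For each type $\tau$, set
\[
q_\tau:=2^{3\tau+10},\qquad A_\tau:=\Z/q_\tau\Z,\qquad\Gamma_\tau:=\prod_{\sigma\in\Lambda(\tau)}A_\sigma .
\]
The other parameters are chosen by induction on $\tau$, in the following order.
\begin{enumerate}[label=(\alph*)]
\item Let $d_\tau:=\prod_{\sigma<\tau}p_\sigma^{\tau2^\sigma|\Gamma_\sigma|}$. Choose an integer $L_\tau\ge q_\tau^3/d_\tau^2$ that is a multiple of $L_\sigma$ and of $M_\sigma$ for all $\sigma<\tau$.
\item Choose distinct primes $P_{\tau,c}\ge2|\Gamma_\tau|L_\tau q_\tau^3$, for $c\in\Gamma_\tau$. Let $M_\tau$ be their product.
\item Choose $p_\tau>0$ so small that $|\Gamma_\tau|p_\tau\le1/(2M_\tau q_\tau^2)$ and that the entropies of the $(P_{\tau,c},q_\tau,p_\tau)$-counters, $c\in\Gamma_\tau$, add up to at most $1/q_\tau$.
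\end{enumerate}

Each node $u$ of type $\tau$ carries one $(P_{\tau,c},q_\tau,p_\tau)$-counter for each $c\in\Gamma_\tau$. All counters are independent. We denote by $\Theta_u(t)$ the state of the counters of $u$ at time $t$, and by $r_{u,c}(t)$ their readings. By (b) and (c),
\begin{equation}\label{e:reading}
\Pb\bigl(r_{u,c}(t+1)\ne r_{u,c}(t)\text{ for some }c\bigr)\le\frac1{L_\tau q_\tau^2}.
\end{equation}

\subsection{The system of a network}

We want each node $u$ to display a \emph{symbol} $a_u(t)\in A_{\tau(u)}$, namely the reading of the counter selected by its controllers:
\begin{equation}\label{e:rule}
a_u(t)=r_{u,c_u(t)}(t),\qquad\text{where }c_u(t):=\bigl(a_{u\sigma}(t)\bigr)_{\sigma\in\Lambda(\tau(u))}.
\end{equation}
This recursion has no starting point, so the process will be defined as a limit.

Let $F$ be a finite set of nodes of types at most $k$. Let $F_k$ be the set of nodes of type at most $k$ in $\cone(F)$, and let $\partial_kF$ be the set of their controllers of type larger than $k$. Both sets are finite. Under \eqref{e:rule},
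\begin{equation}\label{e:local}
(\Theta_u(t),a_u(t))_{u\in F}\ \text{ is a fixed function of }\ (\Theta_u(t))_{u\in F_k}\ \text{ and }\ (a_w(t))_{w\in\partial_kF}.
\end{equation}

\begin{prop}\label{p:exist}
To each network $\V$ one can associate a stationary process $(\Theta_u,a_u)_{u\in\V}$, compatibly with isomorphisms of networks, that satisfies \eqref{e:rule} and the following properties.
\begin{enumerate}[label=(\roman*)]
\item The variables attached to a subnetwork $\W$ form the process associated to $\W$. They are independent of the counters outside $\W$, and also of the variables attached to any subnetwork disjoint from $\W$.
\item For every $k$, the symbols $a_u(0)$ with $\tau(u)\le k$ are independent and uniform, and jointly independent of the variables attached to the nodes of type larger than $k$.
\item For every node $u$ and type $\tau$, the probability that some node of type at least $\tau$ in $\cone(u)$ changes its symbol at a given step is at most $1/(L_\tau q_\tau)$.
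\end{enumerate}
\end{prop}

\begin{proof}
Define the \emph{$k$-truncated process} as follows. Draw the counters and, independently, independent uniform variables $Z_u\in A_{\tau(u)}$. If $\tau(u)>k$, set $a_u(t):=Z_u$ for all $t$. Define the other symbols by \eqref{e:rule}, by descending induction on the type.

This process is stationary. It satisfies (i), because the variables attached to a subnetwork are computed from its own counters and variables $Z_u$. It satisfies (ii) by descending induction: given all variables of larger type, the time $0$ symbols of a type $\tau\le k$ are the readings of prescribed independent counters. For (iii), a symbol of type at least $\tau$ in $\cone(u)$ can change only if a reading changes at a node of type at least $\tau$ in that cone. By \eqref{e:paths} and \eqref{e:reading}, this has probability at most
\[
\sum_{\sigma\ge\tau}\frac{2^\sigma}{L_\sigma q_\sigma^2}\le\frac1{L_\tau q_\tau}.
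\]

Now fix a finite set $F$ of nodes of types at most $k$, an integer $m$, and $k'>k$. The pair
\begin{equation}\label{e:pair}
\bigl((\Theta_u)_{u\in F_k},\ (a_w(0))_{w\in\partial_kF}\bigr)
\end{equation}
has the same law in the $k$-truncated and $k'$-truncated processes, by (i) and (ii). By (iii), the symbols of $\partial_kF$ are constant on $[-m,m]$ outside an event of probability at most $2m|F|/q_{k+1}$. Outside that event, \eqref{e:local} shows that the variables attached to $F$ on $[-m,m]$ are a fixed function of \eqref{e:pair}. So the finite-dimensional laws of the truncated processes are Cauchy in total variation. Stationarity, \eqref{e:rule} and (i)--(iii) pass to the limit.
\end{proof}

We denote by $\bX(\V)$ the shift on this process. By (i), we have $\bX(\V\sqcup\V')\cong\bX(\V)\times\bX(\V')$.

\subsection{Splitting off Bernoulli factors}

\begin{prop}\label{p:split}
Let $\V$ be a network.
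\begin{enumerate}[label=(\roman*)]
\item If $\W$ is a cofinal subnetwork, then $\bX(\V)\cong\bX(\W)\times\bB$ with $\bB$ Bernoulli.
\item $\bX(\V)$ is a K-system.
\item There are cofinal subnetworks $\W$ with $h(\bX(\W))$ arbitrarily small.
\end{enumerate}
\end{prop}

\begin{proof}
(i) The counters outside $\W$ form a Bernoulli system independent of $\bX(\W)$. By cofinality and \eqref{e:rule}, each symbol outside $\W$ is a function of finitely many of these counters and of symbols in $\W$.

(ii) Let $\F_k$ be the factor generated by the nodes of type larger than $k$. These nodes form a cofinal subnetwork. By (i) and Theorem~\ref{t:classic}(iv), the Pinsker factor is contained in every $\F_k$. It remains to see that $\bigcap_k\F_k$ is trivial.

Consider an event that depends on a finite set $F$ of nodes during the times $[-m,m]$. As in the previous proof, for large $k$ it differs from an event determined by \eqref{e:pair} by a set of probability at most $2m|F|/q_{k+1}$. By Proposition~\ref{p:exist}(i) and (ii), the pair \eqref{e:pair} is independent of $\F_{k'}$ as soon as $k'$ exceeds $k$ and the types in $\partial_kF$. Hence our event is independent of $\bigcap_k\F_k$. Such events generate the $\sigma$-algebra, so $\bigcap_k\F_k$ is trivial.

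(iii) A symbol of type $\tau$ changes at a given step with probability at most $1/q_\tau$. By Fano's inequality and (c), the process $(\Theta_u,a_u)$ of a node of type $\tau$ has entropy at most
\[
e_\tau:=(1+3\log q_\tau)/q_\tau,
\]
and $\sum_\tau2^\tau e_\tau<\infty$. Enumerate the nodes as $u_1,u_2,\dots$, and set
\[
\W:=\bigcup_i\{u\in\cone(u_i)\ ;\ \tau(u)\ge k_i\}.
\]
This is a cofinal subnetwork, and $h(\bX(\W))\le\sum_i\sum_{\tau\ge k_i}2^\tau e_\tau$. The bound is as small as we wish if the $k_i$ are large enough.
\end{proof}

For the subnetworks built in (iii), the same series shows that the entropy of $\F_k$ tends to $0$. Thus $(\F_k)$ is a weak Pinsker filtration on $\bX(\W)$.

\begin{defi}
For $h\in\,]0,\infty]$, set $\bX_h(\V):=\bX(\W)\times\bB$, where $\W$ is a cofinal subnetwork with $h(\bX(\W))<h$ and $\bB$ is Bernoulli of entropy $h-h(\bX(\W))$.
\end{defi}

\begin{lem}\label{l:normal}
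$\bX_h(\V)$ is a K-system of entropy $h$, and its isomorphism class does not depend on $\W$. It is unchanged if $\V$ is replaced by a cofinal subnetwork. Moreover,
\[
\bX_{h+h'}(\V\sqcup\V')\cong\bX_h(\V)\times\bX_{h'}(\V').
\]
\end{lem}

\begin{proof}
The K-property follows from Proposition~\ref{p:split}(ii) and Theorem~\ref{t:classic}(iv). Given two choices $\W_1$ and $\W_2$, Proposition~\ref{p:split}(i) writes both resulting systems as the product of $\bX(\W_1\cap\W_2)$ and a Bernoulli system of entropy $h-h(\bX(\W_1\cap\W_2))$. They are isomorphic by Ornstein's theorem. For the last two assertions, choose $\W$ inside the given cofinal subnetwork, or as the disjoint union of the choices made for $\V$ and $\V'$.
\end{proof}

\section{Realizing equidecomposability with K-systems}\label{s:main}

We can now state our main result.

\begin{thm}\label{t:main}
Let a countable group $G$ act on a non-empty set $\Omega$, and let $\R$ be a countable $G$-invariant algebra of subsets of $\Omega$. There are K-systems $\bX_{U,h}$ of entropy $h$, for $U\in\R$ and $h\in\,]0,\infty]$, such that:
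\begin{enumerate}[label=(\roman*)]
\item $\bX_{U\cup V,h+h'}\cong\bX_{U,h}\times\bX_{V,h'}$ whenever $U$ and $V$ are disjoint;
\item $\bX_{U,h}\cong\bX_{V,h}$ if and only if $U\sim V$;
\item $\bX_{U,h}$ is a factor of $\bX_{V,h}$ if and only if $U\precsim V$.
\end{enumerate}
\end{thm}

The substance of the theorem lies in the ``only if'' statements. They rest on a description of all factor maps between the systems of Section~\ref{s:net}, given in Lemma~\ref{l:tech}.

\subsection{The technical lemma}

We first record how a node reveals its controllers. Let $u$ be a node of type $\tau$, and let $J$ be an interval of length $M_\tau$. We say that $u$ is \emph{steady on $J$} if $c_u$ is constant on $J$ and no counter of $u$ slips within $J$.

\begin{lem}\label{l:sep}
Let $u$ be a node of type $\tau$, and let $J$ be an interval of length $M_\tau$.
\begin{enumerate}[label=(\roman*)]
\item The node $u$ is steady on $J$ with probability at least $1-1/q_\tau$.
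\item Suppose that $u$ is steady on $J$, with $c_u=c$. Then, on $J$, $a_u(t)$ depends only on $t$ modulo $P_{\tau,c}$. If $z(t)$ depends only on $t$ modulo $M_\tau/P_{\tau,c}$, then $a_u(t)=z(t)$ for a proportion at most $2/q_\tau$ of the times $t\in J$.
\item Let $u'$ be a node of type $\tau$ in a second network, possibly the same one. For any coupling of the two processes, stationary or not, and any interval $J'$ whose length is a multiple of $M_\tau$,
\[
\avg_{t\in J'}\Pb\bigl(a_u(t)=a'_{u'}(t),\ c_u(t)\ne c'_{u'}(t)\bigr)\le\frac4{q_\tau}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) A slip has probability at most $M_\tau|\Gamma_\tau|p_\tau\le1/(2q_\tau^2)$. By Proposition~\ref{p:exist}(iii), a change of $c_u$ has probability at most $M_\tau/(L_{\tau+1}q_{\tau+1})\le1/(8q_\tau)$.

(ii) Write $P:=P_{\tau,c}$. On $J$, the symbol $a_u$ is the reading of a counter that does not slip. It is therefore a function of $t$ modulo $P$, and it takes each value on at most $\lceil P/q_\tau\rceil\le2P/q_\tau$ residues. By the Chinese remainder theorem, each class modulo $M_\tau/P$ meets each class modulo $P$ exactly once in $J$.

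(iii) Cut $J'$ into intervals of length $M_\tau$. On each of them, both nodes are steady outside an event of probability at most $2/q_\tau$. If they are steady and $c_u\ne c'_{u'}$, then (ii) applies with $z=a'_{u'}$.
\end{proof}

Suppose that the processes of two networks $\W$ and $\W'$ are defined on the same system. We use primes for the variables of $\W'$. Two nodes $v\in\W$ and $w\in\W'$ of the same type are \emph{matched} if, almost surely,
\[
a_{v\pi}(0)=a'_{w\pi}(0)\quad\text{for all but finitely many paths }\pi\text{ from that type}.
\]

\begin{lem}\label{l:tech}
Let $\W$ and $\W'$ be networks and let $\bB$ be a Bernoulli system. Suppose that $\bX(\W)$ is a factor of $\bZ:=\bX(\W')\times\bB$. Then, for every $v_0\in\W$, all but finitely many nodes of $\cone(v_0)$ are matched with a node of $\W'$.
\end{lem}

Here is the plan of the proof. The symbol of $v_0$ is approximated by a finite code on $\bZ$. Take a node $v\in\cone(v_0)$ of large type $\tau$. By Lemma~\ref{l:sep}, the symbol of $v$ can be recovered from a slightly corrupted name of $v_0$. By extremality, it therefore cannot depend much on the counters of $\W'$ of type less than $\tau$, nor on $\bB$. So it is nearly a function of the slower symbols of $\W'$. Such a function can follow the prime period of $v$ only if some node of $\W'$ is running with the same period, which means that its controllers show the same symbols as those of $v$. This agreement then propagates along all paths, and ergodicity makes it almost sure.

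\begin{proof}[Proof of Lemma~\ref{l:tech}]
All variables are viewed on $\bZ$. We can choose a finite set $F\subset\W'$, an integer $m$, a finite-valued i.i.d.\ process $\zeta$ that is a factor of $\bB$, and a function $\varphi(0)$ of
\[
\bigl((\Theta'_w(t),a'_w(t))_{w\in F},\ \zeta(t)\bigr)_{|t|\le m}
\]
such that $\Pb(\varphi(0)\ne a_{v_0}(0))\le1/10$. We write $\varphi(t)$ for its shifts.

Let $v\in\cone(v_0)$ have type $\tau$, where $\tau$ is larger than $|F|$ and than all types in $F$. Below, $o(1)$ denotes a quantity that tends to $0$ as $\tau\to\infty$, uniformly in $v$, with $F$ and $m$ fixed. A cone has finitely many nodes of each type, so it suffices to match $v$ when $\tau$ is large. Set
\[
\Xi(t):=\bigl((\Theta'_w(t))_{w\in F_{\tau-1}},\ \zeta(t)\bigr),\qquad Y(t):=(a'_w(t))_{w\in\partial_{\tau-1}F}.
\]
By Proposition~\ref{p:exist}(i), the processes $\Xi$ and $Y$ are independent. By \eqref{e:local}, $\varphi(t)$ is a function of $(\Xi,Y)$ on $[t-m,t+m]$.

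\subsubsection*{Step 1: Using extremality}

We show that, for large $\tau$, there is a function $\psi$ such that
\begin{equation}\label{e:function}
\Pb\bigl(a_v(0)\ne\psi(Y(0))\bigr)\le1/4.
\end{equation}

The set $F_{\tau-1}$ has at most $\tau2^\sigma$ nodes of each type $\sigma<\tau$. At each step, all their counters are redrawn simultaneously with probability at least $d_\tau$. So $\Xi$ satisfies the hypothesis of Lemma~\ref{l:extremal} with $d=d_\tau$, and this remains true conditionally on $Y(0)$. Put $J:=[0,L_\tau[$ and $\kappa:=a_v(0)$. By (a), the bound in that lemma is at most $1/q_\tau$.

We couple two copies of $\bZ$, marking the second with a tilde, in four stages.
\begin{itemize}
\item Draw $Y(0)=\tilde Y(0)=y$ according to its law.
\item Given $y$, draw $\kappa$ and $\tilde\kappa$ independently, each with law $\mathcal L(\kappa\mid Y(0)=y)$.
\item Draw $(\Xi_J,\tilde\Xi_J)$ according to a $\bar d$-optimal coupling of the conditional laws of $\Xi_J$ given $(y,\kappa)$ and given $(y,\tilde\kappa)$.
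\item Complete each copy according to its conditional law.
\end{itemize}
Lemma~\ref{l:extremal} and the triangle inequality give
\[
\avg_{t\in J}\Pb\bigl(\Xi(t)\ne\tilde\Xi(t)\bigr)\le2/q_\tau .
\]
By Proposition~\ref{p:exist}(iii), each of $Y$ and $\tilde Y$ is constant on $J$ outside an event of probability at most $|F|/q_\tau$. Hence
\[
\avg_{t\in J}\Pb\bigl(\varphi(t)\ne\tilde\varphi(t)\bigr)\le\frac{2m}{L_\tau}+(2m+1)\frac{2+2|F|}{q_\tau}=o(1),
\]
and therefore
\[
\avg_{t\in J}\Pb\bigl(a_{v_0}(t)\ne\tilde a_{v_0}(t)\bigr)\le1/5+o(1).
\]

Choose nodes $v_0=u_0,u_1,\dots,u_n=v$, each $u_{i+1}$ being a controller of $u_i$. Suppose that at time $t$ the two copies agree at $v_0$ and disagree at $v$. Then for some $i<n$ we have $a_{u_i}(t)=\tilde a_{u_i}(t)$ and $c_{u_i}(t)\ne\tilde c_{u_i}(t)$. The types of $u_0,\dots,u_{n-1}$ are distinct and less than $\tau$, and $L_\tau$ is a multiple of $M_\sigma$ for every $\sigma<\tau$. So Lemma~\ref{l:sep}(iii) gives
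\[
\avg_{t\in J}\Pb\bigl(a_v(t)\ne\tilde a_v(t)\bigr)\le\frac15+\sum_{\sigma\ge1}\frac4{q_\sigma}+o(1)\le\frac15+\frac1{100}+o(1).
\]
Each of $a_v$ and $\tilde a_v$ is constant on $J$ with probability at least $1-1/q_\tau$. Thus $\Pb(\kappa\ne\tilde\kappa)\le1/4$ for large $\tau$.

Finally, $\kappa$ and $\tilde\kappa$ are independent and identically distributed given $Y(0)$. Taking for $\psi(y)$ a most likely value of $\kappa$ given $Y(0)=y$, we get $\Pb(\kappa=\psi(Y(0)))\ge\Pb(\kappa=\tilde\kappa)$. This proves \eqref{e:function}.

\subsubsection*{Step 2: Finding a node with the same period}

We return to a single copy of $\bZ$, and now take $J:=[0,M_\tau[$. Let $N$ be the set of nodes of type $\tau$ in $\cone(F)$, so that $|N|\le|F|2^\tau$. Let $S$ be the event that $v$ and all nodes of $N$ are steady on $J$, and that all symbols of type larger than $\tau$ in $\cone(F)$ are constant on $J$. By Lemma~\ref{l:sep}(i) and Proposition~\ref{p:exist}(iii),
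\[
1-\Pb(S)\le\frac{1+|F|2^\tau}{q_\tau}+\frac{|F|}{q_{\tau+1}}=o(1).
\]

Let $D$ be the event that $c_v(0)\ne c'_w(0)$ for every $w\in N$. On $S\cap D$, write $c:=c_v(0)$. Each coordinate of $Y$ is then either constant on $J$ or periodic on $J$ with a period $P_{\tau,c'}$, where $c'\ne c$. So $\psi(Y(t))$ depends only on $t$ modulo $M_\tau/P_{\tau,c}$. By stationarity, \eqref{e:function} and Lemma~\ref{l:sep}(ii),
\[
\frac14\ge\avg_{t\in J}\Pb\bigl(a_v(t)\ne\psi(Y(t))\bigr)\ge\Pb(S\cap D)\Bigl(1-\frac2{q_\tau}\Bigr).
\]
Hence $\Pb(D)\le1/2$ for large $\tau$. In particular $N$ is not empty, and some $w\in N$ satisfies
\begin{equation}\label{e:positive}
\Pb\bigl(c_v(0)=c'_w(0)\bigr)\ge\frac1{|F|2^{\tau+1}}.
\end{equation}

\subsubsection*{Step 3: Proving that $v$ and $w$ are matched}

The two processes are jointly stationary. So, for a non-empty path $\pi$ from $\tau$ ending at the type $\sigma$, Lemma~\ref{l:sep}(iii) gives
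\[
\Pb\bigl(a_{v\pi}(0)=a'_{w\pi}(0),\ c_{v\pi}(0)\ne c'_{w\pi}(0)\bigr)\le4/q_\sigma .
\]
By \eqref{e:paths}, the union of all these events has probability at most
\[
\sum_{\sigma>\tau}4\cdot2^\sigma/q_\sigma\le4^{-\tau}.
\]
For large $\tau$, this is less than the bound in \eqref{e:positive}. With positive probability, we thus have $c_v(0)=c'_w(0)$ while none of these events occurs. In that case, induction on the length of $\pi$ gives $a_{v\pi}(0)=a'_{w\pi}(0)$ for every non-empty path $\pi$.

Consequently, the event
\[
\{a_{v\pi}(0)=a'_{w\pi}(0)\text{ for all but finitely many }\pi\}
\]
has positive probability. By Proposition~\ref{p:exist}(iii), almost surely only finitely many nodes in the cones of $v$ and $w$ change their symbol between times $0$ and $1$. By \eqref{e:paths}, only finitely many paths lead to each of those nodes. The event is therefore invariant modulo null sets. Since $\bZ$ is a K-system, it is ergodic, and the event has probability $1$.
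\end{proof}

\subsection{Application of the technical lemma}\label{s:appl}

We now encode $(G,\Omega,\R)$ in a network. It consists of one ray for each element of a countable set lying over $\Omega$, and one tree for each element of $G$. The trees will force a factor map to act locally by elements of $G$. The rays, which are shared by all the trees, will force it to be injective.

Enumerate $\R$, with repetitions if it is finite. Let $\mathcal C_n$ be the partition of $\Omega$ into non-empty cells generated by the first $n$ sets. Each element of $\R$ is a union of cells of $\mathcal C_n$ for all large $n$.

Choose a countable $G$-invariant set $\Omega_0\subset\Omega$ that meets every non-empty element of $\R$. Put $I:=\Omega_0\times\mathbb N$, with $G$ acting on the first coordinate. We say that $(x,l)\in I$ \emph{lies over} a set if that set contains $x$. Infinitely many elements of $I$ lie over each non-empty element of $\R$. Enumerate $I$ without repetition as $j_1,j_2,\dots$.

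At each level $n\ge1$, we take one type $\ell_n$ and one type $t_{n,C}$ for each $C\in\mathcal C_n$. We number all these types by the positive integers, level after level. The network $\V$ has two kinds of nodes.
\begin{itemize}
\item For $j\in I$ and $n\ge1$, there is a node $[j,n]$ of type $\ell_n$. Its only controller is $[j,n+1]$.
\item For $g\in G$, $n\ge1$ and $C\in\mathcal C_n$, there is a node $(g,n,C)$ of type $t_{n,C}$. Its controllers are the nodes $(g,n+1,C')$ with $C'\in\mathcal C_{n+1}$ and $C'\subset C$, together with $[gj_n,n+1]$ if $j_n$ lies over $C$.
\end{itemize}
The controllers of a node have distinct types, which depend only on the type of the node and belong to the next level. So this defines a scheme and a network over it.

The \emph{support} of $[(x,l),n]$ is $\{x\}$, and the support of $(g,n,C)$ is $gC$. The support of a node contains those of its controllers. Hence, for $U\in\R$, the nodes with support in $U$ form a subnetwork $\V_U$. We set
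\[
\bX_{U,h}:=\bX_h(\V_U).
\]

\begin{prop}\label{p:rigid}
If $\bX_{U,h}$ is a factor of $\bX_{V,h}$, then $U\precsim V$. If these systems are isomorphic, then $U\sim V$.
\end{prop}

\begin{proof}
Write $\bX_{U,h}=\bX(\W)\times\bB$ and $\bX_{V,h}=\bX(\W')\times\bB'$, with $\W$ cofinal in $\V_U$ and $\W'$ cofinal in $\V_V$. The factor map defines both processes on $\bX_{V,h}$.

For $j$ over $U$ and $i$ over $V$, write $j\leftrightarrow i$ if, almost surely,
\[
a_{[j,k]}(0)=a'_{[i,k]}(0)\quad\text{for all large }k.
\]
This makes sense by cofinality. Two distinct nodes of type $\tau$ in the same network show the same symbol with probability $1/q_\tau$, by Proposition~\ref{p:exist}(ii). So each $j$ is related to at most one $i$, and each $i$ to at most one $j$.

Let $e$ be the identity of $G$. For large $n_0$, the set $U$ is a union of cells $C\in\mathcal C_{n_0}$, and the corresponding nodes $(e,n_0,C)$ all belong to $\W$. Apply Lemma~\ref{l:tech} to these finitely many nodes. We obtain $n\ge n_0$ such that, for every cell $C\in\mathcal C_n$ contained in $U$, the node $(e,n,C)$ is matched with a node of $\W'$. That node has the same type, so it has the form $(g_C,n,C)$, and $g_CC\subset V$.

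Let $j=j_s$ lie over such a cell $C$, with $s\ge n$. For every $k>s$, there is a path from $(e,n,C)$ to $[j,k]$: it follows the cells over which $j$ lies up to level $s$, and then follows the ray of $j$. The same path leads from $(g_C,n,C)$ to $[g_Cj,k]$. Therefore
\begin{equation}\label{e:link}
j\leftrightarrow g_Cj\quad\text{for all but finitely many $j$ lying over $C$.}
\end{equation}

Suppose that $g_CC$ and $g_{C'}C'$ intersect, for distinct cells $C,C'\subset U$ of $\mathcal C_n$. Infinitely many $i\in I$ lie over the intersection. By \eqref{e:link}, one of them is related to both $g_C^{-1}i$ and $g_{C'}^{-1}i$. These two elements are distinct, since they lie over disjoint cells, which is a contradiction. So the sets $g_CC$ are disjoint, and $U\precsim V$.

Now assume that the factor map is an isomorphism. Applying the same argument to its inverse, we see that all but finitely many $i$ over $V$ are related to some $j$ over $U$. If $V\setminus\bigcup_Cg_CC$ were not empty, infinitely many $i$ lying over it would be related to distinct elements $j$. This contradicts \eqref{e:link}. Hence $V=\bigsqcup_Cg_CC$, and $U\sim V$.
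\end{proof}

\subsection{Proof of Theorem \ref{t:main}}

By Lemma~\ref{l:normal}, $\bX_{U,h}$ is a K-system of entropy $h$.

Let $U,V\in\R$ be disjoint. Then $\V_U$ and $\V_V$ are disjoint, and we claim that their union is cofinal in $\V_{U\cup V}$. Every ray node of $\V_{U\cup V}$ belongs to this union, since its support is a point. The tree nodes of a given cone all have the same first coordinate $g$. For large $n$, both $g^{-1}U$ and $g^{-1}V$ are unions of cells of $\mathcal C_n$, so a node $(g,n,C)$ of $\V_{U\cup V}$ belongs to $\V_U$ or to $\V_V$. This proves the claim, and (i) follows from Lemma~\ref{l:normal}.

Each $\gamma\in G$ acts on $\V$ by
\[
[j,n]\mapsto[\gamma j,n],\qquad(g,n,C)\mapsto(\gamma g,n,C).
\]
This is an automorphism of the network, and it maps $\V_U$ onto $\V_{\gamma U}$. Hence $\bX_{\gamma U,h}\cong\bX_{U,h}$. If $U=\bigsqcup_iU_i$ and $V=\bigsqcup_ig_iU_i$, write $h=\sum_ih_i$ with all $h_i>0$. By (i),
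\[
\bX_{U,h}\cong\prod_i\bX_{U_i,h_i}\cong\prod_i\bX_{g_iU_i,h_i}\cong\bX_{V,h}.
\]
Together with Proposition~\ref{p:rigid}, this proves (ii).

Finally, suppose that $U\sim U'\subset V$. Write $h=h_1+h_2$ with $h_1>0$ and $0<h_2<\infty$. Then
\[
\bX_{V,h}\cong\bX_{U',h_1}\times\bX_{V\setminus U',h_2}.
\]
The system $\bX_{\varnothing,h_2}$ is Bernoulli, so it is a factor of $\bX_{V\setminus U',h_2}$ by Theorem~\ref{t:classic}. Thus $\bX_{V,h}$ has the factor $\bX_{U',h_1}\times\bX_{\varnothing,h_2}\cong\bX_{U,h}$. Together with Proposition~\ref{p:rigid}, this proves (iii). \qed

\section{Examples of K-systems with isomorphic Cartesian squares}\label{s:ex}

\subsection{Two reflections of the circle}\label{s:reflections}

\begin{proof}[Proof of Theorem~\ref{t:square}]
Fix an irrational number $\alpha$. Let $G$ be the group generated by the two reflections
\[
s(x):=-x,\qquad s'(x):=\alpha-x
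\]
of $\mathbb R/\Z$. Let $E$ be the union of the $G$-orbits of $0$, $1/2$, $\alpha/2$ and $(\alpha+1)/2$. Take $\Omega:=(\mathbb R/\Z)\setminus E$, and let $\R$ consist of the traces on $\Omega$ of the finite unions of arcs with endpoints in $E$. This is a countable $G$-invariant algebra. Consider the two half-circles
\[
U:=\Omega\,\cap\,]0,1/2[,\qquad V:=\Omega\,\cap\,]\alpha/2,(\alpha+1)/2[,
\]
and set $\bX:=\bX_{U,h}$ and $\bY:=\bX_{V,h}$. We have $\Omega=U\sqcup sU=V\sqcup s'V$. So Theorem~\ref{t:main} gives
\[
\bX\times\bX\cong\bX_{\Omega,2h}\cong\bY\times\bY.
\]

For $R\in\R$, let $\partial R\subset E$ be the finite set of points at which the indicator of $R$ jumps. Define
\[
\varepsilon(R):=\#(\partial R\cap\Z\alpha)\bmod2,
\]
where $\Z\alpha$ is viewed in $\mathbb R/\Z$. The boundary of a disjoint union is the symmetric difference of the boundaries, so $\varepsilon$ is additive. It is $G$-invariant, because $\Z\alpha$ is. Thus equidecomposable sets have the same value of $\varepsilon$. As $\alpha$ is irrational, $0$ is the only one of our four endpoints that lies in $\Z\alpha$. Hence $\varepsilon(U)=1$ and $\varepsilon(V)=0$, so $U\not\sim V$.

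The sets $U$ and $V$ have the same Lebesgue measure, $G$ preserves that measure, and every non-empty element of $\R$ has positive measure. So either of the relations $U\precsim V$ and $V\precsim U$ would imply $U\sim V$. By Theorem~\ref{t:main}(iii), neither of $\bX$ and $\bY$ is a factor of the other.
\end{proof}

\subsection{Countable commutative semigroups}

Our second example uses the following result.

\begin{thm}[Ketonen \cite{Ke}]
For every countable commutative semigroup $(M,+)$, there are pairwise non-isomorphic countable Boolean algebras $(B_a)_{a\in M}$ such that $B_{a+b}\cong B_a\times B_b$ for all $a,b\in M$.
\end{thm}

\begin{thm}\label{t:semigroup}
For every countable commutative semigroup $(M,+)$, there are K-systems $\bY_{a,h}$ of entropy $h$, for $a\in M$ and $h\in\,]0,\infty]$, such that
\[
\bY_{a+b,h+h'}\cong\bY_{a,h}\times\bY_{b,h'},
\]
and $\bY_{a,h}\cong\bY_{b,h}$ only if $a=b$. In particular, $a\mapsto\bY_{a,\infty}$ embeds $M$ in the semigroup of isomorphism classes of K-systems.
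\end{thm}

\begin{proof}
Let $\Omega_a$ be the Stone space of $B_a$. These spaces are pairwise non-homeomorphic, and $\Omega_{a+b}$ is homeomorphic to $\Omega_a\sqcup\Omega_b$. Let $\Omega$ be the topological disjoint union of three copies $\Omega_a^0,\Omega_a^1,\Omega_a^2$ of each $\Omega_a$. Let $\R$ consist of the compact open subsets of $\Omega$ and their complements.

For each $a\in M$ and $i\in\{1,2\}$, choose a homeomorphism of $\Omega$ that exchanges $\Omega_a^0$ with $\Omega_a^i$. For each pair $(a,b)$, choose one that exchanges $\Omega_{a+b}^0$ with $\Omega_a^1\sqcup\Omega_b^2$. These homeomorphisms generate a countable group $G$, which preserves the countable algebra $\R$. Set $\bY_{a,h}:=\bX_{\Omega_a^0,h}$.

The product formula follows from Theorem~\ref{t:main}(i) and (ii). If $\bY_{a,h}\cong\bY_{b,h}$, then $\Omega_a^0\sim\Omega_b^0$. The pieces of this equidecomposition are compact and open, so it defines a homeomorphism between $\Omega_a$ and $\Omega_b$. Hence $a=b$.
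\end{proof}

\begin{rmq}
Take $M=\{a,b,z\}$, with every sum equal to $z$. For any finite $h>0$, we get non-isomorphic K-systems $\bX$ and $\bY$ of entropy $h$ such that
\[
\bX\times\bX\cong\bX\times\bY\cong\bY\times\bY,
\]
and whose $n$-fold Cartesian powers are isomorphic for every $n\ge2$. So Thouvenot's cancellation theorem for Bernoulli factors \cite{Th} does not extend to K-factors of finite entropy. Taking $M=\Z/2\Z$ gives a K-system of infinite entropy that is isomorphic to its Cartesian cube but not to its Cartesian square.
\end{rmq}

\end{document}
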